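\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\SI}{\mathrm{SI}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cl}{\operatorname{cl}}

\title{Separating Resolution from Pool Resolution\\
and Clause Learning Proof Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that pool resolution, regWRTI, and depth-first DPLL search with
clause learning do not polynomially simulate resolution. There are
formulas with resolution refutations of size $S$ that require size
$S^{\Omega(\log\log S/\log\log\log S)}$ in these systems, even if every
derived clause may be learned and degenerate or w-resolution inferences
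are allowed. We also prove that regWRTI simulates resolution
quasipolynomially on all formulas, so it has no exponential separation
from resolution, and polynomially on $k$-CNF formulas for every
fixed~$k$. The simulations use no new variables.
\end{abstract}

\section{Introduction}

Most complete SAT solvers combine DPLL backtracking with clause learning
and restarts. With restarts and ideal decisions, clause learning is as
strong as general resolution~\cite{PD,AFT}. Without learning, DPLL is only
as strong as tree-like resolution. This paper concerns the case in between,
a depth-first search that learns clauses but never restarts.

The study of this case began with Beame, Kautz, and Sabharwal~\cite{BKS}.
Van Gelder~\cite{VG} modeled it by \emph{pool resolution}. Buss, Hoffmann,
and Johannsen~\cite{BHJ} modeled it by the system \emph{regWRTI}, which
they proved equivalent to non-greedy DPLL with clause learning, that is,
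to a search that may continue past a conflict. Restarts become unnecessary
once suitable new variables are added to the
formula~\cite{BKS,HBPV,BHJ,BS}. It has remained open whether either system
polynomially simulates resolution on the formula as given.

The first candidates for a separation were the formulas that are hard for
regular resolution. Bonet, Buss, and Johannsen~\cite{BBJ} ruled out two of
them. They gave polynomial size pool refutations, using only input lemmas,
of the guarded graph tautologies of~\cite{AJPU} and the guarded pebbling
formulas of~\cite{Urq}, and they raised the possibility of a general
simulation. Buss and Ko{\l}odziejczyk~\cite{BK} ruled out the Stone
formulas. Buss and Thapen~\cite{BT} then proposed formulas whose short
refutations must have very large height, and showed that a simplified
version of them is easy for pool resolution. To our knowledge, separations
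have so far required an extra restriction, for instance on the width of
learned clauses~\cite{Joh} or on the solver's heuristics~\cite{LFVPG}.

We answer the question in the negative, for all of these systems at once.
We also show that the general simulation suggested in~\cite{BBJ} fails
only narrowly. A resolution refutation of size $S$ can always be converted
to a regWRTI refutation of size $2^{(\log S)^{O(1)}}$, and to one of size
$S^{O(1)}$ if the formula has bounded width.

Three limits should be stated. First, our lower and upper bounds for
general formulas do not match. Second, the simulations are non-greedy and
use w-resolution or degenerate inferences, so they do not imply the upper
bounds of~\cite{BBJ} for more restrictive systems. Third, all results are
about depth-first search, as in~\cite{VG,BHJ,BBJ}. A solver that discards
decisions when it backjumps, and may later make them again, performs
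partial restarts. We claim nothing about that model.

The paper is organized as follows. Section~\ref{sec:prelim} defines the
proof systems and the separating formulas, and states the theorems.
Section~\ref{sec:lower} proves the lower bound. A variable on the current
branch cannot be resolved on until the search backtracks past it. We deduce
that a chain of inferences and lemmas in a small refutation splits into few
stages, each of which avoids many variables. Our formulas force such a
chain to return to every large set of variables over and over. They recycle
variables by means of parities along an expander, a device due to
Razborov~\cite{Raz}. We analyze the parities by a linear closure argument
in the style of Grigoriev~\cite{Gri}.

Section~\ref{sec:tools} develops the tools for the simulations. Its first
step is the method of~\cite{BBJ}: branch off to learn one more clause from
a short list, until no more can be learned. We then imitate restarts by a
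counter, as in~\cite{HBPV,BHJ,BS}. In those papers the counter consists of
new variables. Here it consists of variables of the formula whose values
are already known to be implied. Section~\ref{sec:width} treats formulas of
bounded width, and Section~\ref{sec:general} treats arbitrary formulas.

\section{Preliminaries and switched iteration formulas}\label{sec:prelim}

Clauses contain no complementary literals, and $\var(C)$ is the set of
variables of~$C$. The clauses of the formula being refuted are called
\emph{axioms}. Assignments are partial unless called total. We write $0_X$
and $1_X$ for the constant assignments to a set~$X$. The size of a proof is
its number of lines, and logarithms are to base~$2$.

\begin{definition}
Let $A$ and $B$ be clauses with $\overline x\notin A$ and $x\notin B$.
\emph{W-resolution} on the \emph{pivot} $x$ infers
$(A\setminus\{x\})\cup(B\setminus\{\overline x\})$. \emph{Resolution} is
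the case $x\in A$, $\overline x\in B$. \emph{Degenerate resolution} is
resolution in that case, and otherwise returns a premise in which the
variable $x$ does not occur.
\end{definition}

\begin{definition}
A \emph{search tree} for $F$ is an ordered binary tree in which each inner
node $v$ is labeled with a variable $x_v$ of~$F$, and no variable occurs
twice on a branch. The two edges below $v$ give $x_v$ its two values, in
either order. The \emph{path} of a node is the assignment made on the way
to it from the root. A \emph{search refutation} labels each node $v$ of a
search tree with a clause $C_v$ so that:
\begin{enumerate}
\item[a.] $C_v$ is falsified by the path of $v$;
\item[b.] at an inner node, $C_v$ is inferred from the clauses of the
children by one of the three rules, with pivot~$x_v$;
\item[c.] at a leaf, $C_v$ is an axiom or a \emph{lemma}, that is, the
clause of a node that is earlier in postorder.
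\end{enumerate}
\end{definition}

By condition~a, the root carries the empty clause. The search refutations
that use only resolution form \emph{pool resolution}, or regRTL. Those that
use w-resolution form regWRTL, and those that use degenerate resolution
form \emph{degenerate pool resolution}. For the first two systems,
condition~a is automatic in a regular refutation~\cite{BHJ}. For the third
we make it part of the definition; it holds in the proofs produced by a
depth-first search such as Van Gelder's.

An \emph{input lemma} is the last clause of a subtree that uses only
ordinary resolution and in which every inner node has a leaf as a child.
The systems regRTI and regWRTI are regRTL and regWRTL restricted to input
lemmas. By~\cite{BHJ}, a run of DPLL with clause learning translates into a
regWRTI refutation with polynomial overhead, and the converse holds for
non-greedy runs.

We now define the separating formulas. Let $p$ be a large power of two, and
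put
\[
K=p^4,\quad N=p^7,\quad D=p^3,\quad h=2^{2K},\quad b=3\log p,\quad
m=p^2\log p,\quad \kappa=\Big\lceil\frac{16K}{\log p}\Big\rceil .
\]
There are $N$ variables. Let $Y_0,\dots,Y_{h-1}$ run cyclically through all
$D$-element sets of variables. Since $\binom ND\le 2^K$, each such set
occurs among any $2^K$ consecutive terms. We identify an assignment to
$Y_i$ with a string in $\{0,1\}^D$.

A \emph{cell} is a triple $(i,j,\sigma)$ with $0\le i\le h$, $1\le j<p^3$
and $\sigma\in\{0,1\}^D$. Its \emph{layer} is~$i$. Each cell has $b$
\emph{bits}, and each bit is a sum modulo~$2$ of at most $\kappa$
variables. A total assignment thus gives each cell a value in
$\{0,\dots,p^3-1\}$. There are at most $2^{3K}$ bits in all. We require:
\begin{equation}\label{eq:exp}
\text{if $J$ is a set of bits and $1\le|J|\le mb$, then the sum of $J$ has
more than $\kappa|J|/2$ variables.}
\end{equation}
Lemma~\ref{lem:forms} shows that such bits exist.

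\begin{definition}
The \emph{switched iteration formula} $\SI_p$ forbids the following events.
\begin{enumerate}
\item[($\alpha$)] The start cell $c_0=(0,1,0^D)$ has value $0$.
\item[($\beta$)] A given cell of layer $i<h$ has value $j\ne0$, the set
$Y_i$ is assigned $\sigma$, and the cell $(i+1,j,\sigma)$ has value~$0$.
\item[($\gamma$)] A given cell of layer $h$ has a nonzero value.
\end{enumerate}
The variables of an event are all the variables in the bits of its cells,
together with $Y_i$ in case~($\beta$). For each assignment to these
variables that causes the event, $\SI_p$ has the clause negating that
assignment.
\end{definition}

Informally, a nonzero cell points to a row of the next layer, and the
switch $Y_i$ selects a cell in that row, which must again be nonzero. Since
$\kappa b=O(K)$, the formula has $2^{O(K)}$ clauses, each of width $O(K)$.

\begin{theorem}\label{thm:sep}
The formula $\SI_p$ has a resolution refutation of size $S=2^{O(K)}$. For
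large~$p$, every search refutation of $\SI_p$ has size greater than
\[
2^{K\log p/(4\log\log p)}=S^{\Omega(\log\log S/\log\log\log S)} .
\]
Hence none of regRTI, pool resolution, degenerate pool resolution, regWRTI
and regWRTL polynomially simulates resolution.
\end{theorem}

\begin{theorem}\label{thm:width}
If a $k$-CNF formula has a resolution refutation of size $S$, then it has a
regWRTI refutation of size $S^{2^{O(k)}}$.
\end{theorem}

\begin{theorem}\label{thm:general}
If a CNF formula has a resolution refutation of size $S$, then it has a
regWRTI refutation of size $2^{O(\log^{11}S)}$.
\end{theorem}

Both simulations hold for degenerate pool resolution as well.
Theorem~\ref{thm:sep} shows that the polynomial simulation does not extend
to formulas of width $O(\log S)$.

\section{The lower bound for switched iteration formulas}\label{sec:lower}

Throughout this section, $p$ is sufficiently large.

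\begin{lemma}\label{lem:forms}
The bits can be chosen to satisfy~\eqref{eq:exp}.
\end{lemma}

\begin{proof}
Let each bit be the sum of $\kappa$ variables drawn independently and
uniformly. Fix a set of $j\le mb$ bits. If its sum has at most $\kappa j/2$
variables, then at least $\kappa j/4$ of the $\kappa j$ draws repeat an
earlier draw. As $\kappa j/N=O((\log p)/p)$, this has probability at most
$2^{\kappa j}(\kappa j/N)^{\kappa j/4}\le 2^{-(4-o(1))Kj}$. There are at
most $2^{3Kj}$ such sets, so a union bound applies.
\end{proof}

\begin{lemma}\label{lem:short}
$\SI_p$ has a resolution refutation of size $2^{O(K)}$.
\end{lemma}

\begin{proof}
For each cell, and each assignment $\xi$ to its variables that gives it a
value $j\ne0$, we derive a clause falsified by~$\xi$. We use downward
induction on the layer~$i$. For $i=h$ there is an axiom of type~($\gamma$).
For $i<h$, extend $\xi$ first to $Y_i$, say with values $\sigma$, and then
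to the variables of $(i+1,j,\sigma)$. Every such extension falsifies an
axiom of type~($\beta$) or a clause already derived. This gives a tree-like
derivation with at most $2^{D+\kappa b}$ leaves. At the end, every
assignment to the variables of $c_0$ falsifies a derived clause or an axiom
of type~($\alpha$), and one more tree derives the empty clause.
\end{proof}

We next describe which cells a small set of variables can constrain.

\begin{definition}
For a set $U$ of variables, $L(U)$ is the family of sets of at most $mb$
bits whose sum contains only variables of~$U$. The \emph{closure} $\cl(U)$
is the set of cells that have a bit in some member of $L(U)$.
\end{definition}

The closure is monotone in $U$, and it contains every cell whose variables
all lie in~$U$.

\begin{lemma}\label{lem:closure}
Let $U\subseteq U'$ and $|U'|\le4p^6$. Then $|\cl(U')|\le m$. Moreover, let
$a$ be a total assignment, and prescribe any values for the cells of
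$\cl(U')\setminus\cl(U)$. Then some total assignment takes the prescribed
values and agrees with $a$ on $U$ and on the cells of $\cl(U)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:exp}, each member of $L(U')$ has at most $8p^6/\kappa\le m/2$
elements. So $L(U')$ is closed under symmetric difference. A uniformly
random member therefore contains each bit of $\bigcup L(U')$ with
probability $1/2$, and so $|\bigcup L(U')|\le m$.

The requirements form a linear system over $\mathbb F_2$, with one equation
for each variable of $U$ and one for each of the at most $mb$ bits of
$\cl(U')$. If it is unsolvable, some of the equations sum to $0=1$. The
bits among these form a member of $L(U)$, so they belong to cells of
$\cl(U)$. But then $a$ satisfies every equation in the sum, which is
absurd.
\end{proof}

Now put $t=K\log p/(4\log\log p)$ and $r=\lceil3t/\log p\rceil$. Assume for
a contradiction that $\SI_p$ has a search refutation with at most $2^t$
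nodes. The \emph{branch variables} of a node $v$ are the labels of its
proper ancestors, listed from the root. A branch variable is \emph{present}
at $v$ if it occurs in $C_v$, and \emph{absent} otherwise.

\begin{lemma}\label{lem:restr}
There are a set $R$ of at most $2p^6$ variables with $\cl(R)=\emptyset$,
and an assignment $\pi$ to~$R$, such that the following hold for every node
$v$ whose clause is not satisfied by~$\pi$.
\begin{enumerate}
\item[\rm(a)] $C_v$ has at most $p^6$ variables.
\item[\rm(b)] $C_v$ has at most $2t$ variables in $R$.
\item[\rm(c)] Fewer than $r$ of the first $2D+r$ absent branch variables of
$v$ are in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each variable in $R$ independently with probability $1/p$, and choose
$\pi$ uniformly. A given node is a counterexample to (a), (b) or (c) with
probability at most $(1-\frac1{2p})^{p^6}$, $2^{-2t}$ and $2^{2D+r}p^{-r}$,
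respectively. Each of these is at most $2^{-2t}$. By~\eqref{eq:exp},
\[
\Pr[\cl(R)\neq\emptyset]\le\sum_{j\ge1}2^{3Kj}p^{-\kappa j/2}=o(1).
\]
Finally, $|R|\le2p^6$ with probability at least $1/2$, by Markov's
inequality.
\end{proof}

Fix $R$ and $\pi$, and call a node \emph{live} if $\pi$ does not satisfy its
clause. A \emph{step} is a move of one of two kinds. It goes from an inner
node $v$ to a child $v'$ with $\var(C_{v'})\subseteq\var(C_v)\cup\{x_v\}$,
or from a lemma leaf to an earlier node with the same clause. Steps go
backwards in postorder, so every sequence of steps is finite.

The next definition measures how far such a sequence has advanced through
the tree.

\begin{definition}
A node $v$ is \emph{long} if it has at least $2D$ absent branch variables
outside~$R$, and \emph{short} otherwise. The \emph{trunk} of a long node is
its branch, cut just after the $2D$-th such variable. The trunk of a short
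node is its whole branch.

The interval $I(v)$ is obtained from $[0,1)$ by reading the variables $x$
of the trunk in order. Split the current interval into three consecutive
half-open parts, of relative lengths $\theta$, $\theta$ and $1-2\theta$.
Here $\theta=1/\log p$ if $x\in R$, and $\theta=p^{-6}$ otherwise. Keep the
first part if $x$ is absent and the branch turns left at~$x$. Keep the
second if $x$ is absent and the branch turns right. Keep the third if $x$
is present.
\end{definition}

\begin{lemma}\label{lem:interval}
In any sequence of steps through live nodes, the interval changes fewer
than $2^K$ times. If a step from $v$ to $v'$ does not change it, then $v$
is long, and $v'$ has the same trunk with the same absent variables.
\end{lemma}

\begin{proof}
We claim that every step from $v$ to $v'$ is of one of three types.
\begin{enumerate}
\item[(1)] $v$ is long, and $v'$ has the same trunk with the same absent
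variables.
\item[(2)] $v$ is short, the trunk grows by one variable, and $I(v')$ is
one of the three parts of~$I(v)$.
\item[(3)] $I(v')$ lies entirely to the left of $I(v)$.
\end{enumerate}
Suppose $v'$ is a child of~$v$. As $x_v$ is not a branch variable of~$v$,
every variable absent at $v$ is absent at~$v'$. If some variable of the
trunk of $v$ becomes absent, the first one to do so gives~(3). Otherwise we
have (1) or~(2).

Suppose instead that $v$ is a lemma leaf. The branches of $v$ and $v'$ then
separate at some variable~$y$, where $v$ turns right and $v'$ turns left.
Their common clause is falsified by both paths, so $y$ is absent at both
nodes. Above $y$ they have the same branch and the same absent variables.
We get (3) if $y$ is in the trunk of~$v$, and (1) if it is not. This proves
the claim.

By Lemma~\ref{lem:restr}, the trunk of a live node has at most $p^6$
present and at most $2D$ absent variables outside~$R$. It has at most $2t$
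present and at most $r-1$ absent variables in~$R$. So its interval has
length at least
\[
\mu=(1-2p^{-6})^{p^6}\cdot p^{-12D}\cdot\Big(1-\frac2{\log p}\Big)^{2t}
\cdot(\log p)^{-3t/\log p}=2^{-(3/4+o(1))K}.
\]
Indeed the last factor is $2^{-3K/4}$ and the others are $2^{-o(K)}$. No
step raises the right endpoint of the interval, and a step of type~(3)
lowers it by at least~$\mu$. At most $N$ steps of type~(2) can occur
without a step of type~(3) in between. So there are at most
$(N+1)(1/\mu+1)<2^K$ changes.
\end{proof}

We will take steps while maintaining an assignment that falsifies the
current clause and is locally consistent with the axioms.

\begin{definition}
Let $a$ be a total assignment and $U$ a set of variables. A \emph{gap} is a
cell $(i+1,j,\sigma)\in\cl(U)$ of value $0$ such that some cell of $\cl(U)$
in layer $i$ has value~$j$. A variable $y\in Y_i$ \emph{excuses} this gap
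if $a(y)\ne\sigma(y)$. Let $0\le d<h$ and $P\subseteq U$ with $|P|\le m$.
The triple $(a,U,P)$ is \emph{$d$-good} if:
\begin{enumerate}
\item[a.] all nonzero cells of $\cl(U)$ are in layers at most $d$, and
$c_0$ is nonzero if $c_0\in\cl(U)$;
\item[b.] every gap outside layer $d+1$ is excused by a variable of $P$.
\end{enumerate}
It is \emph{clean} if the gaps in layer $d+1$ are also excused by variables
of~$P$. A \emph{$d$-state} for a node $v$ is a $d$-good triple with
$U=\var(C_v)\cup R\cup P$ in which $a$ extends $\pi$ and falsifies~$C_v$.
\end{definition}

A good triple stays good when $U$ is replaced by a subset containing~$P$,
and the same is true of cleanness. A clean $d$-state is a $d'$-state
whenever $d\le d'<h$. A node with a state is live, so in a state
$|U|\le3p^6+m$. This leaves room to add $D$ variables within the bound of
Lemma~\ref{lem:closure}.

\begin{lemma}\label{lem:extend}
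Let $(a,U,P)$ be $d$-good, $U\subseteq U'$ and $|U'|\le4p^6$. Then
$(a',U',P)$ is $d$-good for some $a'$ that agrees with $a$ on~$U$.
\end{lemma}

\begin{proof}
Call the cells of $\cl(U)$ old, and the other cells of $\cl(U')$ new. A new
cell $(i,j,\sigma)$ is \emph{demanded} if it is $c_0$, or if $i\le d$ and an
old cell of layer $i-1$ has value~$j$. For a demanded cell, prescribe a
value $j'\ne0$ such that no cell $(i+1,j',\cdot)$ is in $\cl(U')$. This is
possible because $p^3-1>m$. For the other new cells prescribe~$0$. Take
$a'$ from Lemma~\ref{lem:closure}.

Condition~a clearly holds. By the choice of~$j'$, no gap is caused by the
value of a new cell. So a gap is either an old gap, with the same excuses
in~$P$, or a new cell that an old cell points to but that was not demanded.
In the latter case it lies in layer $d+1$.
\end{proof}

\begin{lemma}\label{lem:states}
Let $(a,U,P)$ be a $d$-state for $v$.
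\begin{enumerate}
\item[\rm(a)] If the state is clean, then $C_v$ is not an axiom.
\item[\rm(b)] If $C_v$ is not an axiom, then some step leads from $v$ to a
node that has a $d$-state with the same set~$P$.
\item[\rm(c)] If $Y_d\cap U=\emptyset$, then $v$ has a clean $d$-state.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $C_v$ is an axiom, then $a$ causes its event, and the cells of that
event lie in $\cl(U)$. Events of types ($\alpha$) and~($\gamma$) contradict
condition~a. An event of type~($\beta$) is a gap with no excuse.

(b) At a lemma leaf, keep the same state. At an inner node, add $x_v$ to
$U$ by Lemma~\ref{lem:extend}. The new assignment falsifies~$C_v$. For each
of the three rules, it therefore falsifies a premise whose variables lie in
$\var(C_v)\cup\{x_v\}$. Step to that premise and shrink~$U$.

(c) Pass to a $d$-good triple $(a',U',P)$ with $U'=U\cup Y_d$. There are at
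least $2^{D-mb}>m$ ways to assign $Y_d$, leaving the rest of $a'$ as it is,
that preserve all the bits of $\cl(U')$. There are at most $m$ gaps. So one
of these assignments differs from $\sigma$ for every gap $(d+1,j,\sigma)$.
After this change every gap is excused by a variable of $P\cup Y_d$, and
the values on $U$ are unaffected. Let $P'$ consist of one such variable for
each gap, and shrink $U'$ to $\var(C_v)\cup R\cup P'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
The upper bound is Lemma~\ref{lem:short}. For the lower bound, note that the
root has a clean $0$-state with $P=\emptyset$, because $\cl(R)=\emptyset$.
We take steps from the root in \emph{stages}.

A stage starts at a node $v$ with a clean $d$-state $(a,U,P)$. By
Lemma~\ref{lem:states}(a), $C_v$ is not an axiom. Choose a set $X$ of $D$
variables disjoint from $U$ as follows. If $v$ is long, take $X$ among the
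$2D$ absent variables of its trunk that are outside~$R$; this is possible
since $|P|\le D$. If $v$ is short, take any such $X$ that avoids the pivot
of~$v$, if $v$ has one. Choose $d'$ with $d\le d'<d+2^K$ and $Y_{d'}=X$.
Regard the state as a $d'$-state. Take steps by Lemma~\ref{lem:states}(b)
until the interval changes or an axiom is reached. Let $w$ be the node at
which this happens.

We claim that $X\cap\var(C_w)=\emptyset$. If $v$ is short, the stage has a
single step by Lemma~\ref{lem:interval}, and the claim follows from the
choice of~$X$. If $v$ is long, consider the node from which the last step
was taken. By Lemma~\ref{lem:interval}, the members of $X$ are absent
branch variables of that node. So they neither occur in its clause nor
serve as its pivot, and the claim again follows.

The set $P$ has not changed during the stage. So Lemma~\ref{lem:states}(c)
gives a clean $d'$-state for~$w$. Hence $C_w$ is not an axiom, and the
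stage ended because the interval changed. The next stage starts at~$w$.

Each stage raises $d$ by less than $2^K$, and $h=2^{2K}$. We can therefore
carry out $2^K$ stages, all through live nodes. This contradicts
Lemma~\ref{lem:interval}.
\end{proof}

\section{Learning below dead leaves}\label{sec:tools}

The parameters of the last two sections are no longer in force. Let
$\Pi=C_1,\dots,C_S$ be a resolution refutation of~$F$, and let $x_i$ be the
pivot used to derive $C_i$, if there is one. After discarding what is not
used, we may assume that every axiom occurs in $\Pi$ and that the number
$n$ of variables is at most~$S$.

We build a search tree from left to right, always working at the leftmost
unfinished leaf. We identify a leaf with its path. A clause is
\emph{available} if it is an axiom or an input lemma already derived. An
assignment is \emph{refuted} if it falsifies an available clause. A leaf is
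\emph{dead} if it is refuted. A dead leaf can be finished at once by
labeling it with such a clause. It can also be expanded first, and then all
leaves below it are dead. We finish dead leaves silently when we have no
use for them.

Once all leaves are finished, label the remaining inner nodes by
w-resolution. Each clause is then falsified by its path, so the result is a
regWRTI refutation. Labeling them by degenerate resolution instead gives a
degenerate pool refutation.

\begin{definition}
An assignment $\alpha$ is \emph{learnable via} a set $Y$ disjoint from
$\dom\alpha$ if there is an assignment $\omega$ to $Y$ such that
$\alpha\cup\omega$ is refuted and $\alpha\cup\{y=1-\omega(y)\}$ is refuted
for each $y\in Y$.
\end{definition}

\begin{lemma}\label{lem:batch}
Let $\lambda$ be a dead leaf and let $Y$ be disjoint from $\dom\lambda$. Let
$\mathcal A$ be a nonempty family of assignments, each compatible with
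$\lambda$ and learnable via a subset of~$Y$. An \emph{address} of $\alpha$
is an assignment to all variables outside $Y\cup\dom\lambda$ that is
compatible with~$\alpha$. If the members of $\mathcal A$ can be given
distinct addresses, then a subtree of size $O(n|\mathcal A|)$ at $\lambda$
makes them all refuted.
\end{lemma}

\begin{proof}
Grow a tree below $\lambda$ that branches on the address variables in a
fixed order and has a leaf for each address in use. At the leaf for
$\alpha$, do nothing if $\alpha$ is already refuted. Otherwise extend the
path so that it contains~$\alpha$. Let $A$ and $A_y$ be available clauses
falsified by $\alpha\cup\omega$ and $\alpha\cup\{y=1-\omega(y)\}$. As
$\alpha$ is not refuted, $y$ occurs in~$A_y$. Resolve $A$ successively with
$A_y$, for those $y$ in $\dom\omega$ that occur in~$A$. This is an input
derivation by ordinary resolution, and its pivots are distinct and are not
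on the path. It ends in a clause falsified by~$\alpha$.
\end{proof}

Distinct addresses exist if each member of $\mathcal A$ leaves at least
$\log|\mathcal A|$ address variables unassigned. In particular they exist
if $|\mathcal A|=1$.

\begin{definition}
An assignment $\rho$ is \emph{$q$-saturated} if the following holds for
every $\alpha\supseteq\rho$ and every set $Z$ of at most $q$ variables
outside $\dom\alpha$. If each extension of $\alpha$ to $Z$ falsifies an
axiom, then $\alpha$ is refuted.
\end{definition}

The next lemma uses the method of~\cite{BBJ}.

\begin{lemma}\label{lem:sat}
Suppose that every $q$-saturated leaf can be finished by a subtree of size
at most~$T$. Then $F$ has a regWRTI refutation of size $O(nS^{2^q}T)$.
\end{lemma}

\begin{proof}
Let $\Gamma_j$ be the set of clauses with a resolution derivation of height
at most $j$ from~$F$. Two clauses have at most one resolvent, so
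$|\Gamma_j|\le S^{2^j}$. Let $\rho$ be the current leaf. Suppose that some
$C\in\Gamma_q$ is not available, is not satisfied by~$\rho$, and is the
resolvent of two available clauses on a pivot outside $\dom\rho$. Extend
the branch leftwards until it falsifies~$C$, and derive $C$ there. This
makes $C$ available and creates at most $n$ unfinished leaves. It can
happen at most $S^{2^q}$ times in all.

If there is no such $C$, then $\rho$ is $q$-saturated, and we finish it. To
see this, we show by induction on $|Z|$ that $\alpha$ falsifies an
available clause of $\Gamma_{|Z|}$. This is trivial for $Z=\emptyset$.
Otherwise take $z\in Z$. Both extensions of $\alpha$ to $z$ falsify
available clauses of $\Gamma_{|Z|-1}$. If one of these omits~$z$, we are
done. If not, their resolvent is falsified by $\alpha$, and it must be
available.
\end{proof}

From now on we work below a $q$-saturated leaf, after some further
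branching that leads to a leaf~$\rho_0$. Saturation is inherited
by~$\rho_0$. We suppress $\rho_0$ in the notation. Thus all assignments
tacitly include it, clauses that it satisfies are ignored, and ``variable''
means one of the variables that it leaves unassigned. From that point on,
$n$ is the number of these variables.

The basic operation of both simulations is a \emph{round}. It runs through
$\Pi$ for many assignments at once. Each of them uses its own implied
variables as a counter.

\begin{definition}
A round takes place at a dead leaf $\lambda$. It is specified by an
assignment $\gamma\subseteq\lambda$, a variable $f\notin\dom\lambda$, a set
$B$ disjoint from $\dom\lambda\cup\{f\}$, and a set of assignments called
\emph{jobs}. The set $Z=(\dom\lambda\setminus\dom\gamma)\cup\{f\}$ must
have at most $q$ elements. Each job $\tau$ must extend $\gamma$, assign no
variable of~$Z$, and give no variable of $B$ the value~$1$. Put
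$O_\tau=B\setminus\dom\tau$. We require that $\tau$ be \emph{ready}, meaning
that $\tau\cup\{y=0\}$ is refuted for every $y\in O_\tau$.

For $0\le i\le S$, an \emph{$i$-cover} of $\tau$ is an assignment $\alpha$
to variables outside $\dom\tau\cup O_\tau\cup Z$ such that every extension
of $\tau\cup\alpha\cup1_{O_\tau}$ to $Z$ falsifies an axiom or one of
$C_1,\dots,C_i$. An \emph{$i$-task} of $\tau$ is an assignment
$\tau\cup\alpha$, where $\alpha$ is an inclusion-minimal $i$-cover.
\end{definition}

\begin{lemma}\label{lem:tasks}
Let $\tau$ be a job.
\begin{enumerate}
\item[\rm(a)] There are at most $S^{2^q}$ minimal $i$-covers. Each assigns
only variables from at most $2^q$ clauses of~$\Pi$, and these are axioms if
$i=0$. The only $S$-task is~$\tau$.
\item[\rm(b)] Every $0$-task is learnable via $O_\tau$.
\item[\rm(c)] Suppose all $(i-1)$-tasks are refuted. Then each $i$-task is
refuted or is learnable via $\{x_i\}$, and in the latter case
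$x_i\notin\dom\lambda\cup\{f\}\cup B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A minimal cover is determined by choosing one falsified clause for each
assignment to~$Z$. The empty assignment is an $S$-cover, since $C_S$ is
empty.

(b) Take $\omega=1_{O_\tau}$, and use saturation and readiness.

(c) Let $\alpha$ be an $i$-cover. An assignment that falsifies $C_i$ and
gives $x_i$ a value falsifies a premise of~$C_i$. So $\alpha$ is an
$(i-1)$-cover if $C_i$ is an axiom, or if $x_i$ is assigned by $\rho_0$ or
lies in $\dom\tau\cup\dom\alpha\cup O_\tau\cup Z$. Otherwise both
extensions of $\alpha$ to $x_i$ are $(i-1)$-covers. It remains to note that
every cover contains a minimal one, and that
$\dom\lambda\cup\{f\}\cup B\subseteq\dom\tau\cup O_\tau\cup Z$.
\end{proof}

A round is carried out as follows. Branch on~$f$. At the left child, learn
the $0$-tasks of all jobs by Lemma~\ref{lem:batch} with $Y=B$. At the right
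child, branch on $B$ in a fixed order, far enough to reach all the
\emph{slots}. A slot of $\tau$ is a leaf that assigns all of $B$ and is
zero on $B\setminus O_\tau$. The job $\tau$ has $2^{|O_\tau|}$ slots. They
are dead, and they are compatible with all its tasks. We learn the
remaining tasks of $\tau$ at its slots, in order of increasing~$i$, using
Lemmas \ref{lem:tasks}(c) and~\ref{lem:batch}. At the end, all jobs are
refuted.

Different jobs share slots. So in each application we must say how the
tasks are distributed over the slots, and check that there are enough
addresses.

\section{Refutations of bounded width formulas}\label{sec:width}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Put $q=k+1$, $L=S^{2^q}$ and $K=\lceil2^k\ln(SL)\rceil$, and let
\[
M=kK+\lceil\log L\rceil+k2^q,\qquad K'=K+kK+1+M=2^{O(k)}\log S .
\]
By Lemma~\ref{lem:sat}, it suffices to finish a $q$-saturated leaf in size
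$S^{2^{O(k)}}$.

Restrict the axioms by the current path. If one of them becomes empty, the
leaf is dead. Otherwise take a maximal family of restricted axioms on
pairwise disjoint sets of variables. If it has fewer than $K'$ members,
branch on all their variables and repeat. This shortens every unsatisfied
axiom, so it happens at most $k$ times on a branch. We obtain at most
$2^{k^2K'}$ leaves, each of which is dead or has $K'$ disjoint nonempty
restricted axioms.

Let $\rho_0$ be a leaf of the second kind. By renaming literals, assume that
these $K'$ axioms are positive. Let $B_1,\dots,B_K$ be the variable sets of
$K$ of them, let $B$ be their union, and put $b=|B|\le kK$. Let
$A_1,\dots,A_b$ be $b$ more of the axioms, and let $f$ be a variable of yet
another. At least $M$ variables remain.

We branch completely on $\var(A_1)$, then on $\var(A_2)$, and so on. The
assignment that falsifies $A_j$ is always placed leftmost. We use that leaf
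for a round, and continue to $A_{j+1}$ only at the other leaves. We
maintain the following invariant.
\begin{quote}
When we reach a node $\gamma$ that assigns exactly the variables of
$A_1,\dots,A_j$ and satisfies these clauses, the assignment
$\gamma\cup0_{B\setminus O}$ is refuted for every $O\subseteq B$ with
$|O|\le j$.
\end{quote}
This holds for $j=0$, since $0_B$ falsifies an axiom. For $j=b$ it says
that $\gamma$ is dead.

Let $j<b$, and let $\lambda$ extend $\gamma$ by falsifying $A_{j+1}$. We run
a round at the dead leaf~$\lambda$, with $Z=\var(A_{j+1})\cup\{f\}$. The
jobs are the assignments $\gamma\cup0_{B\setminus O}$ such that $|O|=j+1$
and $O$ meets every~$B_i$. They are ready by the invariant. If $O$ misses
some $B_i$, then $0_{B\setminus O}$ already falsifies an axiom. So the round
establishes the invariant for all other extensions of $\gamma$ to
$\var(A_{j+1})$.

It remains to carry out the round. There are at most $2^bL$ many $0$-tasks.
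By Lemma~\ref{lem:tasks}(a), each leaves at least $M-k2^q\ge b+\log L$
address variables unassigned, so they have distinct addresses.

Each job has at most $SL$ further tasks, and we give it $SL$ slots of its
own. Write a slot as $(s_1,\dots,s_K)$, where $s_i$ is an assignment
to~$B_i$. For each $O$ that meets every $B_i$, choose a random slot as
follows. Independently for each~$i$, let $s_i$ be $0_{B_i}$ with
probability $2^{-k}$, and the characteristic function of $O\cap B_i$
otherwise. Fix a slot and sum its probability over all these sets~$O$. The
sum is a product of $K$ factors. The $i$-th factor is $1-2^{-k}$ if
$s_i\ne0_{B_i}$, and is at most $(2^k-1)2^{-k}$ if $s_i=0_{B_i}$. So the
sum is at most
\[
(1-2^{-k})^K\le\frac1{SL}.
\]
Hence any $c$ jobs have at least $cSL$ slots between them. By Hall's
theorem, the jobs can be given pairwise disjoint sets of $SL$ slots. Each
job now learns its tasks from left to right, one per slot.

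Below $\rho_0$ there are at most $2^{kb}$ rounds, each of size $O(2^bSLn)$.
The total size is $S^{2^{O(k)}}$.
\end{proof}

\section{Refutations of arbitrary formulas}\label{sec:general}

In general there may be no large family of short disjoint axioms, and dead
leaves are harder to come by. We will show that a single dead leaf
suffices. Assume $S$ is large, let $\ell$ be the least power of two with
$\ell\ge\log S$, and put
\[
K=4\ell,\quad u=8\ell^3,\quad g=2^{11}\ell^5,\quad q=\log u+\log g+4,\quad
Q=2^q=2^{18}\ell^8 .
\]
We first remove wide clauses by the standard argument of~\cite{CEI,BW}.

\begin{lemma}\label{lem:narrow}
Below any leaf there is a tree with $2^{O(Q\ell^3)}$ leaves, each with the
following property. If $n$ variables are unassigned, then every clause of
$\Pi$ that is not satisfied has at most $n/(24Q)$ unassigned variables.
\end{lemma}

\begin{proof}
We proceed in phases. In a phase that starts with $n'$ unassigned
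variables, call a clause wide if it is not satisfied and has more than
$n'/(48Q)$ unassigned variables. While there is a wide clause and more than
$n'/2$ variables are unassigned, branch on a literal that occurs in at
least a $1/(96Q)$ fraction of the wide clauses. On any branch, such a
literal is made true only $O(Q\ell)$ times in a phase. So a phase has
$2^{O(Q\ell^2)}$ leaves. If it ends with more than $n'/2$ variables
unassigned, or with none, we stop. Otherwise we start a new phase. A branch
has at most $\ell+1$ phases.
\end{proof}

Let $\rho_0$ be a leaf of this tree, grown below a $q$-saturated leaf. If
$n<16Q\ell$, we finish $\rho_0$ by branching on all variables. So assume
$n\ge16Q\ell$.

\begin{lemma}\label{lem:main}
Let $\lambda$ be a dead leaf that assigns at most $n/2$ variables, and let
$\gamma\subseteq\lambda$ omit at most two of them. Then a subtree of size
$2^{O(Q\ell)}$ at $\lambda$ makes $\gamma$ refuted.
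\end{lemma}

\begin{proof}
We first partition the variables outside $\dom\lambda$. Choose a set $E$ of
$4Q\ell$ of them at random. A clause of $\Pi$ has $2\ell$ or more variables
in $E$ with probability at most
\[
\binom{4Q\ell}{2\ell}(12Q)^{-2\ell}<2^{-2\ell}.
\]
So we can fix $E$ such that no clause of $\Pi$ does. The set $E$ will
supply addresses. Reserve a set $U$ of $\log u$ variables, a set $G$ of
$\log g$ variables, and a variable~$f$. Divide the rest into \emph{blocks}
$V_1,\dots,V_r$, where $2\le r\le\ell$, such that $|V_i|=2^{i-1}g$ for $i<r$
and $2^{r-1}g\le|V_r|\le3\cdot2^{r-1}g$. Divide each block other than $V_r$
into $K$ equal \emph{pieces}.

An assignment to a whole block is \emph{light} if it has fewer than $K$
ones. A light assignment to $V_i$, $i<r$, is zero on some piece. There are
at most $2^{2K\ell^2}$ ways to assign any given set of blocks lightly.

Branch completely on~$U$. This gives $u$ dead leaves, and we use each for
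at most one \emph{rail}. A rail has a \emph{spine} $X=\{z_1,\dots,z_c\}$,
which is a piece or is empty. Branch on $z_1,\dots,z_c$ in turn, placing
the value $1$ on the left and continuing on the right. Below each of the
resulting $c+1$ leaves, branch completely on~$G$. This gives $(c+1)g$ dead
leaves $\lambda_1,\lambda_2,\dots$, from left to right. Let $\gamma_j$ be
$\gamma$ together with the zeros that $\lambda_j$ assigns to~$X$. Then
\[
\gamma\subseteq\gamma_1\subseteq\gamma_2\subseteq\dots\subseteq\gamma\cup0_X,
\]
and $\lambda_j$ assigns at most $q-1$ variables outside $\dom\gamma_j$.

\medskip\noindent\emph{Claim.}
Let $W$, $B$ and $X$ be disjoint subsets of $E\cup V_1\cup\dots\cup V_r$,
with $|B|\le(c+1)g$. Let $\mathcal H$ be a family of assignments with
domain~$W$. Suppose one of the following holds.
\begin{enumerate}
\item[(i)] $\gamma\cup\eta\cup\xi$ is refuted for all $\eta\in\mathcal H$
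and all assignments $\xi$ to~$B$.
\item[(ii)] $B$ is a block, $W$ is a union of blocks, $\mathcal H$ consists
of the assignments that are light on each of them, and
$\gamma\cup\eta\cup\xi$ is refuted for all $\eta\in\mathcal H$ and all
light assignments $\xi$ to~$B$.
\end{enumerate}
Then one rail with spine $X$ makes $\gamma\cup\eta\cup0_X$ refuted for all
$\eta\in\mathcal H$. The rail has size $O(n^2g|\mathcal H|2^{|B|})$ in
case~(i), and $2^{O(Q\ell)}$ in case~(ii).

\medskip
To prove the claim, write $B=\{y_1,\dots,y_b\}$ and $B_m=\{y_1,\dots,y_m\}$.

In case~(i), at $\lambda_j$ we learn $\gamma_j\cup\eta\cup\xi$ for all
$\eta\in\mathcal H$ and all assignments $\xi$ to $B_{b-j}$. Each is
learnable via $\{y_{b-j+1}\}$. Any two of them conflict on an address
variable, so Lemma~\ref{lem:batch} applies. We are done after~$\lambda_b$.

In case~(ii), at $\lambda_j$ for $j=1,\dots,K-1$ we learn
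$\gamma_j\cup\eta\cup0_{B\setminus O}$ for all $\eta\in\mathcal H$ and all
$O\subseteq B$ with $|O|=j$. These are learnable via~$O$. Indeed, setting
$O$ to ones makes $B$ light, and setting one member of $O$ to zero gives
the case $j-1$. There are at most $|\mathcal H|n^K\le2^{Q\ell}$ of them and
they leave $E$ unassigned, so they have distinct addresses.

The following statement now holds for $m=b$, with $\lambda_j$ the last leaf
used.
\begin{quote}
$\gamma_j\cup\eta\cup0_{B_m\setminus O}$ is refuted for all
$\eta\in\mathcal H$ and all $O\subseteq B_m$ with $|O|=K-1$.
\end{quote}
Given this for some $m\ge K$, run a round at $\lambda_{j+1}$ with
$\gamma_{j+1}$, $f$ and~$B_m$. The jobs are the assignments
$\gamma_{j+1}\cup\eta\cup0_{B_m\setminus O}$ with $O\subseteq B_m$ and
$|O|=K$. They are ready. Those with $y_m\in O$ give the statement for
$m-1$. We reach $m=K-1$ after $b$ leaves in all, and then
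$\gamma_b\cup\eta$ is refuted.

We must check that these rounds can be carried out. There are at most
$2^{Q\ell}$ jobs, and each has at most $S^Q\le2^{Q\ell}$ many $i$-tasks for
each~$i$. By Lemma~\ref{lem:tasks}(a) and the choice of~$E$, every task
leaves more than $2Q\ell$ variables of $E$ unassigned. So the $0$-tasks
have distinct addresses.

Each job has $2^K\ge S^4$ slots. Divide them into $S$ consecutive groups of
at least $S^3$ slots. Color every slot of the round with a uniformly random
variable. There are at most $3^n$ jobs, so the probability that some group
of some job misses some color is at most $3^nSn(1-1/n)^{S^3}<1$. Fix a
coloring for which this does not happen. Each job learns its unrefuted
$i$-tasks at a slot of color $x_i$ in its $i$-th group. At any one slot
there are then at most $2^{2Q\ell}$ tasks, all learnable via the same
variable. They have distinct addresses, so Lemma~\ref{lem:batch} applies.
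Counting tasks and slots gives the size bound, and the claim is proved.

\medskip
For $I\subseteq\{1,\dots,r\}$, let $H(I)$ be the statement that
$\gamma\cup\eta$ is refuted for every $\eta$ made up of light assignments
to the blocks $V_i$, $i\in I$. Our goal is $H(\emptyset)$.

We first obtain $H(\{1,\dots,r\})$. By saturation, every extension of
$\gamma$ to $E\cup V_1\cup\dots\cup V_r$ is refuted, since at most $q$
variables remain. Apply case~(i) with $X=\emptyset$ and $B=V_1$, where
$\mathcal H$ consists of the assignments that are light on $V_2,\dots,V_r$
and arbitrary on~$E$. Then apply case~(i) once for each piece $X$ of~$V_1$,
with $B=E$ and with $\mathcal H$ the assignments that are light on
$V_2,\dots,V_r$. This is allowed because $g^2/K=|E|$. Every light
assignment to $V_1$ is zero on some piece, so $H(\{1,\dots,r\})$ follows.
These rails have size $2^{O(Q\ell)}$.

Case~(ii) provides two further moves.
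\begin{enumerate}
\item[a.] If $1\notin I$, one rail with empty spine and $B=V_1$ takes
$H(I\cup\{1\})$ to $H(I)$.
\item[b.] If $i,i+1\notin I$, then $K$ rails take $H(I\cup\{i+1\})$ to
$H(I\cup\{i\})$. Their spines are the pieces of~$V_i$, and $B=V_{i+1}$.
This is allowed because $2^{i-1}g^2/K\ge3\cdot2^ig$.
\end{enumerate}
Thus $i$ moves take $H(\{i,\dots,r\})$ to $H(\{i+1,\dots,r\})$: lower the
index $i$ step by step to~$1$, and then remove it. We reach $H(\emptyset)$
using at most $1+K+Kr^2\le u$ rails in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $F$ is unsatisfiable, some axiom is not satisfied by~$\rho_0$. Let
$l_1,\dots,l_k$ be its unassigned literals. By Lemma~\ref{lem:narrow},
$k\le n/2$. Branch on these literals in turn, making each false on the left
and continuing on the left. Let $\gamma_j$ make $l_1,\dots,l_j$ false. From
left to right, the leaves are $\lambda_k=\gamma_k$ and
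$\lambda_j=\gamma_j\cup\{l_{j+1}=1\}$ for $j=k-1,\dots,0$.

The assignment $\gamma_k$ is refuted. If $\gamma_j$ is refuted and $j\ge1$,
then $\lambda_j$ is dead, and Lemma~\ref{lem:main} applied at $\lambda_j$
makes $\gamma_{j-1}$ refuted. So every leaf is dead when we reach it, and
$\rho_0$ is finished in size $2^{O(Q\ell)}$. By Lemmas \ref{lem:sat}
and~\ref{lem:narrow}, the whole refutation has size
$2^{O(Q\ell^3)}=2^{O(\log^{11}S)}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJPU} M.~Alekhnovich, J.~Johannsen, T.~Pitassi, and A.~Urquhart,
\emph{An exponential separation between regular and general resolution},
Theory of Computing 3 (2007), 81--102.

\bibitem{AFT} A.~Atserias, J.~K. Fichte, and M.~Thurley,
\emph{Clause-learning algorithms with many restarts and bounded-width
resolution}, J. Artificial Intelligence Research 40 (2011), 353--373.

\bibitem{BKS} P.~Beame, H.~Kautz, and A.~Sabharwal, \emph{Towards
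understanding and harnessing the potential of clause learning},
J. Artificial Intelligence Research 22 (2004), 319--351.

\bibitem{BS} P.~Beame and A.~Sabharwal, \emph{Non-restarting SAT solvers
with simple preprocessing can efficiently simulate resolution},
Proc. AAAI 2014.

\bibitem{BW} E.~Ben-Sasson and A.~Wigderson, \emph{Short proofs are
narrow---resolution made simple}, J. ACM 48 (2001), 149--169.

\bibitem{BBJ} M.~L. Bonet, S.~Buss, and J.~Johannsen, \emph{Improved
separations of regular resolution from clause learning proof systems},
J. Artificial Intelligence Research 49 (2014), 669--703; arXiv:1208.2469.

\bibitem{BHJ} S.~Buss, J.~Hoffmann, and J.~Johannsen, \emph{Resolution
trees with lemmas: Resolution refinements that characterize DLL algorithms
with clause learning}, Logical Methods in Computer Science 4(4:13) (2008).

\bibitem{BK} S.~Buss and L.~Ko{\l}odziejczyk, \emph{Small stone in pool},
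Logical Methods in Computer Science 10(2:16) (2014).

\bibitem{BT} S.~Buss and N.~Thapen, \emph{A simple supercritical tradeoff
between size and height in resolution}, ECCC Report TR24-001 (2024).

\bibitem{CEI} M.~Clegg, J.~Edmonds, and R.~Impagliazzo, \emph{Using the
Groebner basis algorithm to find proofs of unsatisfiability},
Proc. STOC 1996, 174--183.

\bibitem{Gri} D.~Grigoriev, \emph{Linear lower bound on degrees of
Positivstellensatz calculus proofs for the parity}, Theoretical Computer
Science 259 (2001), 613--622.

\bibitem{HBPV} P.~Hertel, F.~Bacchus, T.~Pitassi, and A.~Van Gelder,
\emph{Clause learning can effectively p-simulate general propositional
resolution}, Proc. AAAI 2008, 283--290.

\bibitem{Joh} J.~Johannsen, \emph{An exponential lower bound for
width-restricted clause learning}, Proc. SAT 2009, 128--140.

\bibitem{LFVPG} C.~Li, N.~Fleming, M.~Vinyals, T.~Pitassi, and V.~Ganesh,
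\emph{Towards a complexity-theoretic understanding of restarts in SAT
solvers}, Proc. SAT 2020.

\bibitem{PD} K.~Pipatsrisawat and A.~Darwiche, \emph{On the power of
clause-learning SAT solvers as resolution engines}, Artificial Intelligence
175 (2011), 512--525.

\bibitem{Raz} A.~Razborov, \emph{A new kind of tradeoffs in propositional
proof complexity}, J. ACM 63(2) (2016), article 16.

\bibitem{Urq} A.~Urquhart, \emph{A near-optimal separation of regular and
general resolution}, SIAM J. Computing 40 (2011), 107--121.

\bibitem{VG} A.~Van Gelder, \emph{Pool resolution and its relation to
regular resolution and DPLL with clause learning}, Proc. LPAR 2005,
580--594.

\end{thebibliography}

\end{document}
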